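\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}

\title{Lower bounds for the $L^1$ discrepancy of discs and half-planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We prove that any $N$ points in the two-dimensional torus have $L^1$ discrepancy $\gtrsim_\eps N^{1/4-\eps}$ with respect to discs. The exponent is sharp, and errors of this size occur with both signs. We also prove that the $L^1$ discrepancy with respect to half-planes is $\gtrsim \log N$.
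\end{abstract}

\maketitle

\section{Introduction}

Discrepancy theory asks how well $N$ points can imitate a continuous distribution. Since the work of Roth \cite{Ro}, most lower bounds in the subject have come from orthogonality, and so they are bounds for a mean square. A mean square can be large because of a few exceptional test sets. It does not tell us the average size of the error, and it does not tell us the sign. Both questions lead to the $L^1$ norm, about which much less is known. For axis-parallel rectangles there is a lower bound $\sqrt{\log N}$ due to Hal\'asz \cite{Ha}. In this paper we treat discs and half-planes, using an idea from incidence geometry.

Our first main result concerns discs. Let $P$ be a set of $N$ points in $\TT^2 = \RR^2/\ZZ^2$, with repetitions allowed. For $x \in \TT^2$ and $0<r<1/2$, put
$$ D_P(x,r) = |P \cap B(x,r)| - \pi r^2 N. $$
Norms of $D_P$ are taken with respect to $dx\,dr$. Schmidt \cite{Sc} proved that some disc has error $\gtrsim_\eps N^{1/4-\eps}$. Beck \cite{B87} and Montgomery \cite{Mo} proved the sharp estimate
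\begin{equation} \label{BM} \| D_P \|_{L^2} \gtrsim N^{1/4}. \end{equation}

An estimate like (\ref{BM}) need not survive in $L^1$. For half-planes, the best possible $L^2$ discrepancy is also of order $N^{1/4}$ (see Beck \cite{B83} and Alexander \cite{Al}). But Beck and Chen \cite{BC93} showed that a suitable piece of a square grid has $L^1$ discrepancy $\lesssim (\log N)^2$. We show that there is no such collapse for discs.

\begin{theorem} \label{discs} For every set $P$ of $N$ points in $\TT^2$ and every $\eps>0$,
$$ \| D_P \|_{L^1} \gtrsim_\eps N^{1/4 - \eps}. $$
\end{theorem}

We do not know of an earlier lower bound for this norm by any positive power of $N$. Since $D_P$ has mean zero, its positive and negative parts have the same integral. So Theorem \ref{discs} gives a one-sided form of Schmidt's theorem.

\begin{cor} \label{onesided} For every set $P$ of $N$ points in $\TT^2$ and every $\eps>0$,
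$$ \sup D_P \gtrsim_\eps N^{1/4-\eps} \quad \textrm{ and } \quad \sup (-D_P) \gtrsim_\eps N^{1/4-\eps}. $$
\end{cor}

The exponent $1/4$ is sharp in both statements, because there are sets with $\|D_P\|_{L^\infty} \lesssim N^{1/4} \sqrt{\log N}$ (cf. \cite{BC87}). One might guess that Theorem \ref{discs} holds with $\eps = 0$, as (\ref{BM}) does. This is false, and the counterexample comes from Besicovitch sets.

\begin{theorem} \label{example} There are $N$-point sets $P_N \subset \TT^2$ with $\| D_{P_N} \|_{L^1} = o(N^{1/4})$ as $N \to \infty$. \end{theorem}

The proof of Theorem \ref{discs} is local, and it also gives an $L^1$ version of Beck's theorem on spherical caps \cite{B84}. Let $\sigma$ be normalized area on $S^2$, and let $C(x,h) = \{ y \in S^2 : x \cdot y \ge h\}$.

\begin{theorem} \label{caps} For every set $P$ of $N$ points in $S^2$ and every $\eps>0$,
$$ \int_{-1}^1 \int_{S^2} \Big| |P \cap C(x,h)| - N \sigma(C(x,h)) \Big| \, d\sigma(x)\, dh \gtrsim_\eps N^{1/4-\eps}. $$
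\end{theorem}

We now return to half-planes. The Beck--Chen bound was extended to half-spaces by Chen and Travaglini \cite{CT}. It raises the question whether the $L^1$ discrepancy has to grow at all (see \cite[Section 3.2]{Ma} for an account of the problem). To our knowledge, no lower bound tending to infinity was known. Our second main result supplies one.

\begin{theorem} \label{halfplanes} Let $d \ge 2$, and let $\sigma$ be a probability measure on the unit ball of $\RR^d$ with density at most $A$. For every set $P$ of $N$ points in the unit ball,
$$ \int_{S^{d-1}} \int_{\RR} \Big| |\{ p \in P : p \cdot e \le s \}| - N \sigma \{ x : x \cdot e \le s \} \Big| \, ds\, de \gtrsim_{d,A} \log N. $$
\end{theorem}

In particular, for a convex body in the plane, the optimal $L^1$ discrepancy for half-planes lies between $\log N$ and $(\log N)^2$. We do not determine the exact power of the logarithm.

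The square grid shows where the logarithm comes from. Consider the strips which are expected to contain $w$ grid points. Most of them contain very nearly $w$ points. The exceptions follow a lattice direction whose rows have $\sim w$ points each, and for them the error is $\sim w$. They make up a fraction $\sim 1/w$ of the strips, so each dyadic $w$ contributes $\sim 1$ to the $L^1$ norm. We will see that no set does better than this on average over $w$.

Our main tool comes from the work of Guth, Solomon and Wang \cite{GSW} on incidences between balls and tubes. They split an incidence count into high and low frequencies. Either orthogonality controls the count (the thin case), or the tubes accumulate on heavy balls (the thick case). Cohen, Pohoata and Zakharov \cite{CPZ} showed that this high-low method also gives lower bounds for incidences. Here we use it to pass from $L^2$ to $L^1$. Orthogonality produces a definite amount of $L^2$ mass, and the task is to control the part of that mass which sits on a heavy set. For half-planes, the heavy set consists of strips with too many points, and these strips create discrepancy themselves. For discs, $D_P$ is essentially a solution of the wave equation with $r$ as time, and curvature prevents the heavy set from carrying the mass.

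We write $e(t) = e^{2\pi i t}$ and $e_\theta = (\cos\theta, \sin\theta)$. For bounded $N$ our lower bounds hold simply because a point count is an integer, so we always assume that $N$ is large.

\section{Finding heavy strips}

In this section and the next, we work in the following setting. The set $P$ consists of $N$ points in a disc of radius $O(N)$, and $\mu$ is its counting measure. The measure $\sigma$ lives on the same disc, has mass $N$ and density $\lesssim 1/N$, and gives mass at most $h$ to every strip of width $h$. We put $\nu = \mu - \sigma$. For the strip $S_w(\theta,s) = \{ x : |x \cdot e_\theta - s| \le w\}$, we define
$$ n_w(\theta,s) = \mu(S_w(\theta,s)), \qquad d_w(\theta,s) = \nu(S_w(\theta,s)). $$
So $n_w - 2w \le d_w \le n_w$. We call the strip heavy if $n_w \ge 4w$. Integrals over strips are with respect to $ds\, d\theta$ on $\RR \times [0,2\pi]$. Finally, for $a \in P$ let
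$$ \tau_w(a) = \sum_{b \in P} \min \left( \frac{|a-b|}{w}, \frac{w^3}{|a-b|^3} \right). $$
This quantity measures how many points of $P$ lie at distance roughly $w$ from $a$.

\begin{prop} \label{heavystrips} There is a constant $c_0>0$ with the following property. Suppose that $1 \le w \le N^{1/5}$, that $P' \subset P$, and that $\tau_w(a) \le c_0$ for all $a \in P'$. Let $n'_{2w} = |P' \cap S_{2w}|$. Then either

\vskip5pt

{\bf Thin case.} $\displaystyle |P'| \lesssim w^{-1} \int_{\{n_{2w} < 8w\}} d_w^2$, or

\vskip5pt

{\bf Thick case.} $\displaystyle |P'| \lesssim w^{-1} \int_{\{n_{2w} \ge 8w\}} n'_{2w}\, n_{2w}$.
\end{prop}

To read the statement, take $|P'| \sim N$ and note that the strips meeting our disc have measure $\sim N$. The thin case says that $d_w^2$ has average $\gtrsim w$ even after the heavy strips are removed. On the remaining strips $|d_w| \lesssim w$, so $|d_w|$ has average $\gtrsim 1$. This is the behavior of the grid.

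\begin{proof} Fix a smooth even function $\psi$, supported in $[-2,2]$, with $\int \psi = 0$ and $\int_{-1}^1 \psi > 0$. We test $d_w$ against a high-frequency part of the counting function of $P'$:
$$ G(\theta,s) = \sum_{a \in P'} \psi \left( \frac{s - a \cdot e_\theta}{w} \right). $$

Suppose that $\Psi$ is smooth, even, compactly supported and of mean zero, and let $k_\Psi(x) = \int_0^{2\pi} \Psi(x \cdot e_\theta)\, d\theta$. Then $k_\Psi(x) = 2\pi \Psi(0) + O(|x|)$. For large $|x|$, the cancellation of $\Psi$ gives
$$ k_\Psi(x) = 2 \int \Psi(y) (|x|^2 - y^2)^{-1/2}\, dy = O(|x|^{-3}). $$
Put $\Sigma = \sum_{a \in P'} \mu(B(a,w)) \ge |P'|$. Taking $\Psi = \psi * 1_{[-1,1]}$, which has $\Psi(0)>0$, we get
$$ \int G\, d_w = w \sum_{a \in P'} \int k_\Psi \Big( \frac{x-a}{w} \Big) d\nu(x) = w \sum_{a \in P'} \Big( 2\pi \Psi(0) \mu(B(a,w)) + O(\tau_w(a)) + O(w^2/N) \Big). $$
If $c_0$ is small, this is $\gtrsim w \Sigma$. The same computation with $\Psi = \psi * \psi$ gives $\int G^2 \lesssim w \Sigma$.

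If at least half of $\int G\, d_w$ comes from the set $\{n_{2w} < 8w\}$, then Cauchy--Schwarz gives the thin case. On the other set we have $|G| \lesssim n'_{2w}$ and $|d_w| \le n_{2w}$, and so otherwise we get the thick case.
\end{proof}

\section{Proof of Theorem \ref{halfplanes}}

A random direction in $\RR^d$ is a random direction in a random 2-plane, and the projection of $\sigma$ to any 2-plane has density $\lesssim_d A$. So it is enough to treat $d=2$. We dilate by the factor $2AN$ and multiply $\sigma$ by $N$. This puts us in the setting of the last section, with constants depending on $A$. Let
$$ D(\theta,s) = \nu \{ x : x \cdot e_\theta \le s \}, \qquad I = \int |D|. $$
We have to prove that $I \gtrsim N \log N$. Below, $w$ and $h$ always denote powers of 2.

\subsection{Summing over scales} The first lemma lets us add the contributions of different widths.

\begin{lemma} \label{scales} We have $\sum_w \int \min( d_w^2/w, |d_w|) \lesssim I$. In particular,
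\begin{equation} \label{thinsum} \sum_w w^{-1} \int_{\{n_{2w} < 8w\}} d_w^2 \lesssim I \end{equation}
and
\begin{equation} \label{heavysum} \sum_w \int_{\{n_w \ge 4w\}} n_w \lesssim I. \end{equation}
\end{lemma}

\begin{proof} Fix $\theta$ and $w$. For almost every $s$, we have $d_w(s) = D(s+w) - D(s-w)$. Write $D = D_1 + D_2$, where $D_1 = \max(-w, \min(D,w))$. The function $D$ jumps upward at finitely many points and decreases at rate at most 1 in between. So the negative variation of $D_2$ is at most $|\{ |D| \ge w\}|$. Since $D_2$ has compact support, its total variation is at most twice as large. Therefore
\begin{align*} \int \min( d_w^2/w, |d_w|)\, ds &\lesssim w^{-1} \int D_1^2 \, ds + \int |D_2(s+w) - D_2(s-w)|\, ds \\
&\lesssim w^{-1} \int \min(|D|,w)^2\, ds. \end{align*}
Now use $\sum_w w^{-1} \min(|D|,w)^2 \lesssim |D|$ and integrate in $\theta$. For the last two claims, note that $|d_w| \le 8w$ in (\ref{thinsum}), and $d_w \ge n_w/2 \ge w$ in (\ref{heavysum}).
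\end{proof}

\subsection{Removing heavy balls} Let $M = c_1 \log N$, where $c_1$ is a small constant chosen below. We call $a \in P$ good if

\begin{enumerate}
\item $\mu(B(a,h)) \le 8h$ for every $h \ge N^{1/10}$, and
\item $\mu(B(a,N^{2/5})) \le M$.
\end{enumerate}

\begin{lemma} \label{good} Either $I \gtrsim NM$, or at least $N/2$ points are good. \end{lemma}

\begin{proof} Suppose that $a$ violates (1) at radius $h$. Whenever $|s - a \cdot e_\theta| \le h$, the strip $S_{2h}(\theta,s)$ contains $B(a,h)$ and so is heavy. Hence $a$ contributes $\gtrsim N^{1/10}$ to the left side of (\ref{heavysum}). If $N/4$ points violate (1), then $I \gtrsim N^{11/10}$.

Next suppose that $N/4$ points violate (2). They can be covered by at most $N/M$ balls of radius $2N^{2/5}$. Let $\ell = c \sqrt{NM}$, and let $\Omega$ be the union of the concentric balls of radius $2\ell$. Let $\phi \ge 0$ be a smooth radial bump on the unit disc with integral 1, and put $\phi_\ell(x) = \ell^{-2}\phi(x/\ell)$. Then
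$$ \int_\Omega \mu * \phi_\ell \ge N/4, \qquad \int_\Omega \sigma * \phi_\ell \lesssim |\Omega|/N \lesssim c^2 N. $$
For small $c$, we conclude that $\| \nu * \phi_\ell \|_{L^1} \gtrsim N$. On the other hand, Fourier inversion in polar coordinates gives
$$ \nu * \phi_\ell(x) = \int_0^{2\pi} \big(g * D(\theta,\cdot)\big)(x \cdot e_\theta)\, d\theta, \qquad \hat g(\rho) = \pi i \rho |\rho| \hat\phi(\ell \rho, 0). $$
By scaling, $\|g\|_{L^1} \lesssim \ell^{-2}$. Since $\nu * \phi_\ell$ is supported in a disc of radius $O(N)$, we get $\| \nu * \phi_\ell \|_{L^1} \lesssim N \ell^{-2} I$. So $I \gtrsim \ell^2 \sim NM$.
\end{proof}

The second half of this proof is a form of the comparison between Wasserstein and sliced Wasserstein distances (cf. \cite{BG}).

\subsection{Thick case} Let $n^g_w$ be the number of good points in $S_w$. One rich line may make strips of many different widths heavy. The next lemma shows that the widest of them dominates.

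\begin{lemma} \label{thick} $\displaystyle \sum_{w \ge N^{1/10}} w^{-1} \int_{\{n_w \ge 4w\}} n^g_w\, n_w \lesssim I$. \end{lemma}

\begin{proof} In this proof, a pair $(a,b)$ consists of a good point $a$ and any point $b \in P$. Let $T_h(a,b)$ be the $h$-neighborhood of the segment $ab$. Let $m(a,b)$ be the largest $h \ge N^{1/10}$ with $\mu(T_h(a,b)) \ge 32h$, and let $m(a,b)=0$ if there is no such $h$. If $h \ge |a-b|$, then $T_h(a,b) \subset B(a,2h)$. So condition (1) shows that $m(a,b) \le |a-b|$.

Take a strip $S_h$ with $h \ge N^{1/10}$, and list its points in order along the strip. The points listed between $a$ and $b$ lie in $T_{2h}(a,b)$. Therefore,
\begin{equation} \label{ranks} \textrm{if } a,b \in S_h \textrm{ and } m(a,b) \le h, \textrm{ then their places in the list differ by less than } 64h. \end{equation}
Also, the strips $S_h$ containing both $a$ and $b$ have measure $\lesssim h^2/|a-b|$, and this bound is attained up to a constant when $h \le |a-b|$.

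By (\ref{ranks}), $n^g_w n_w$ is at most $128 w n_w$ plus the number of pairs in $S_w$ with $m(a,b) > w$. The first term is handled by (\ref{heavysum}). The second contributes
\begin{equation} \label{energy} \lesssim \sum_{m(a,b) > 0} \ \sum_{w < m(a,b)} \frac{w}{|a-b|} \lesssim \sum_{h \ge N^{1/10}} \ \sum_{m(a,b) = h} \frac{h}{|a-b|}. \end{equation}

Fix $h$. If $S_h$ contains a pair with $m(a,b) = h$, then the concentric strip $S_{2h}$ contains $T_h(a,b)$ and is heavy. By (\ref{ranks}), $S_h$ contains at most $128 h n_{2h}$ such pairs. Integrating over all strips, we get
$$ \sum_{m(a,b) = h} \frac{h^2}{|a-b|} \lesssim h \int_{\{n_{2h} \ge 8h\}} n_{2h}. $$
So (\ref{energy}) is $\lesssim I$, again by (\ref{heavysum}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{halfplanes}] By Lemma \ref{good}, we may assume that half of the points are good. We use the $\sim \log N$ widths with $N^{1/10} \le w \le N^{1/5}$. Let $a$ be good. Each point within distance $N^{2/5}$ of $a$ contributes $O(1)$ to $\sum_w \tau_w(a)$. By condition (1), the other points contribute $\lesssim \sum_w w^3 N^{-4/5} \lesssim 1$ in total. Hence $\sum_w \tau_w(a) \lesssim M$.

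Let $P_w$ be the set of good points with $\tau_w(a) \le c_0$. If $c_1$ is small enough, every good point belongs to $P_w$ for at least half of our widths. So $\sum_w |P_w| \gtrsim N \log N$. Now we apply Proposition \ref{heavystrips} to each $P_w$. The widths in the thin case contribute $\lesssim I$ to this sum by (\ref{thinsum}), and the widths in the thick case contribute $\lesssim I$ by Lemma \ref{thick}. Therefore $I \gtrsim N \log N$.
\end{proof}

\section{Waves with small $L^1$ norm}

For discs, we need to know that a wave with small $L^1$ norm in space-time has small initial data. With $L^{4/3}$ in place of $L^1$, this follows by duality from the local smoothing theorem of Guth, Wang and Zhang \cite{GWZ}. That route does not reach $L^1$, and we do not use their theorem. Instead, we prove an $L^2$ estimate with a weight which is small wherever the wave is large.

Let $\omega(y) = \pi^{-1} (1+y^2)^{-1}$. For a vector $v \in \RR^n$, where $n=2$ or $3$, put
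$$ \cA_v h(z) = \int h(z + y v)\, \omega(y)\, dy. $$
These operators commute and preserve integrals. For a basis $B = (v_1, \dots, v_n)$, put $\cA_B = \cA_{v_1} \cdots \cA_{v_n}$. By a weight we mean a continuous function which is bounded above and bounded below by a positive constant. The average of a weight varies slowly:
\begin{equation} \label{slow} \cA_B V \Big(z + \sum y_i v_i \Big) \lesssim (1+|y|)^{2n} \cA_B V(z). \end{equation}
We call a Schwartz function $u$ adapted to $B$ if each $v_i \cdot \eta$ stays in an interval of length $O(1)$ as $\eta$ ranges over the support of $\hat u$.

\begin{lemma} \label{locconst} If $u$ is adapted to $B$ and $V$ is a weight, then $\int |u|^2 (\cA_B V)^{-2} \lesssim \int |u|^2 V^{-2}$. \end{lemma}

\begin{proof} We first recall the Plancherel--P\'olya inequality $|u|^{2/3} \lesssim \cA_B (|u|^{2/3})$. After an affine change of variables and a modulation, it is enough to check it at the origin when $B$ is the standard basis and $\hat u$ is supported in a fixed ball. Let $m = \sup |u(y)| (1+|y|)^{-9}$. Since $u = u * \phi$ for a fixed Schwartz function $\phi$,
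$$ m \lesssim \int |u| (1+|y|)^{-9} \le m^{1/3} \int |u|^{2/3} (1+|y|)^{-6} \lesssim m^{1/3} \cA_B(|u|^{2/3})(0), $$
which proves the inequality. By H\"older, it follows that $|u|^2 \lesssim \cA_B(|u|^2 V^{-2}) (\cA_B V)^2$. Divide by $(\cA_B V)^2$ and integrate.
\end{proof}

\subsection{Heavy sets for the parabola} Let $K$ be a large power of 2. In this section, $\psi$ is a smooth function supported in $[-1,1]$ with $\sum_{j \in \ZZ} \psi(\cdot - j) = 1$.

\begin{prop} \label{parabola} Let $u$ be a Schwartz function on $\RR^2$ with $\hat u$ supported where $|\eta_1| \le 5/2$ and $|\eta_2 - \eta_1^2| \le 10 K^{-2}$. Define $\hat u_j = \psi(K\eta_1 - j) \hat u$. Let $L \ge 1$, and let $V$ be a weight such that $\cA_v V \le L V$ for $v = (K,0)$ and for all
$$ v = \frac{K^2}{m} \Big( -\frac{2j}{K}, 1 \Big), \qquad |j| \le 3K, \quad m = 1,2,4,\dots,K. $$
Then
$$ \sum_j \int |u_j|^2 V^{-2} \lesssim L^{20} (\log K)^4 \int |u|^2 V^{-2}. $$
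\end{prop}

\begin{proof} Let $V_0 = \cA_{(K,0)} \cA_{(0,K)} V$ be the low-frequency part of the weight, and let
$$ \Sigma = \sum_j \int |u_j|^2 V_0^{-2} < \infty. $$
Since $V_0 \le L^2 V$, the sum we want to estimate is at most $L^4 \Sigma$.

We have $u_j(y) = \int u(y_1 - Kh, y_2) \check\psi(h) e(jh)\, dh$. Bessel's inequality on unit intervals in $h$ gives
$$ \sum_j |u_j(y)|^2 \lesssim \int |u(y_1 - Kh, y_2)|^2 (1+|h|)^{-20}\, dh. $$
Together with (\ref{slow}), this shows that
\begin{equation} \label{bessel} \Sigma \lesssim \int |u|^2 V_0^{-2}. \end{equation}
For a parameter $H$, define the heavy set $E = \{ V > H V_0 \}$. By Markov's inequality, $E$ has density $\lesssim 1/H$ in every ball of radius $K$.

\vskip5pt

{\bf Thin case.} If at least half of the integral in (\ref{bessel}) comes from outside $E$, then $\Sigma \lesssim H^2 \int |u|^2 V^{-2}$. We will take $H = C L^8 (\log K)^2$, and then this is the desired bound.

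\vskip5pt

{\bf Thick case.} We rule out the other possibility by showing that
\begin{equation} \label{heavymass} \int_E |u|^2 V_0^{-2} \lesssim L^4 H^{-1/2} (\log K) \Sigma. \end{equation}
We use the biorthogonality argument of Fefferman \cite{Fe} and C\'ordoba \cite{Co}. For a block $J$ of consecutive indices, let $u_J = \sum_{j \in J} u_j$. A Whitney decomposition gives $|u|^2 \le \sum_{(J,J')} |u_J u_{J'}|$. Here $J$ and $J'$ are dyadic blocks of the same length $m \le K$ at distance $\lesssim m$, and the distance is $\sim m$ unless $m=1$. Each index belongs to $O(\log K)$ of the pairs.

Fix a pair $(J,J')$ and an index $j_0 \in J$. Let $B$ be the basis $v_1 = (K,0)$, $v_2 = (K^2/m)(-2j_0/K,1)$. For $j \in J \cup J'$ and $\eta$ in the support of $\hat u_j$, we have
$$ v_1 \cdot \eta = j + O(1), \qquad v_2 \cdot \eta = \frac{(j-j_0)^2 - j_0^2}{m} + O(1). $$
So $u_j$ is adapted to $B$. Tile the plane by translates $Q$ of the parallelogram spanned by $B$. Let $\phi_Q$ be the affine copy, associated to $Q$, of a fixed Schwartz function with compact Fourier support and with $|\phi| \ge 1$ on the unit square. For $j \in J$ and $j' \in J'$, a point in the Fourier support of $\phi_Q^2 u_j u_{j'}$ determines $j+j'$ up to $O(1)$ and $(j-j')^2$ up to $O(m)$. Hence it determines $(j,j')$ up to $O(1)$. By Plancherel and Bernstein's inequality,
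$$ \int_Q |u_J u_{J'}|^2 \lesssim \sum_{j,j'} \int |\phi_Q u_j|^2 |\phi_Q u_{j'}|^2 \lesssim |Q|^{-1} \Big( \sum_{j \in J \cup J'} \int |\phi_Q u_j|^2 \Big)^2. $$
Since $Q$ is covered by $O(|Q|/K^2)$ balls of radius $K$, we have $|E \cap Q| \lesssim |Q|/H$. So
$$ \int_{E \cap Q} |u_J u_{J'}| \lesssim H^{-1/2} \sum_{j \in J \cup J'} \int |\phi_Q u_j|^2. $$

Put $W = \cA_B V_0$. The averaging operators commute, so $W \le L^2 V_0$. Multiply the last inequality by $\sup_Q W^{-2}$ and sum over $Q$, using (\ref{slow}). We get
$$ \int_E |u_J u_{J'}| V_0^{-2} \lesssim L^4 H^{-1/2} \sum_{j \in J \cup J'} \int |u_j|^2 W^{-2} \lesssim L^4 H^{-1/2} \sum_{j \in J \cup J'} \int |u_j|^2 V_0^{-2}, $$
where the last step is Lemma \ref{locconst}. Summing over the pairs gives (\ref{heavymass}).
\end{proof}

\subsection{A maximal estimate} To construct weights, we need a version of the Nikodym maximal estimate of Mockenhaupt, Seeger and Sogge \cite{MSS}. We write points of $\RR^3$ as $(x,t)$ and frequencies as $(\xi,\tau)$.

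\begin{lemma} \label{maximal} Suppose that $v_0, \dots, v_n \in \RR^3$ lie on a convex curve in an affine plane, with $n \ge 2$. Then
$$ \big\| \max_i |\cA_{v_i} h| \big\|_{L^2(\RR^3)} \lesssim (\log n) \|h\|_{L^2(\RR^3)}. $$
If $v_i = \kappa (e_i,1)$ with unit vectors $e_i \in \RR^2$ and $0 < \kappa \le 1$, then also
$$ \big\| \max_i |\cA_{v_i} h(\cdot,0)| \big\|_{L^2(\RR^2)} \lesssim \kappa^{-1} (\log n) \|h\|_{L^2(\RR^3)}. $$
\end{lemma}

\begin{proof} List the vectors in order along the curve. For any $\zeta \in \RR^3$, the sequence $v_i \cdot \zeta$ splits into at most three monotone runs, and so does every subsequence. For a monotone sequence $s_i$,
\begin{equation} \label{variation} \sum_i |g(s_{i+1}) - g(s_i)|^2 \lesssim \|g\|_{H^1(\RR)}^2. \end{equation}
(Use Cauchy--Schwarz on the gaps of length at most 1, and the Sobolev inequality near the endpoints of the longer gaps.) As in the Rademacher--Menshov theorem, binary expansion of $i$ gives
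$$ \max_i |\cA_{v_i} h| \le |\cA_{v_0} h| + \sum_{1 \le 2^l \le n} \Big( \sum_i |\cA_{v_{(i+1)2^l}} h - \cA_{v_{i 2^l}} h|^2 \Big)^{1/2}. $$
We estimate each term by Plancherel and (\ref{variation}). For the first claim, $\cA_v$ has multiplier $\hat\omega(v \cdot \zeta)$, and $\hat\omega \in H^1$. For the second, let $\tilde h$ be the Fourier transform of $h$ in $x$. The Fourier transform of $\cA_{v_i} h(\cdot,0)$ is $g_\xi(e_i \cdot \xi)$, where
$$ g_\xi(s) = \int \tilde h(\xi,t) e(ts) \kappa^{-1} \omega(t/\kappa)\, dt, $$
and $\|g_\xi\|_{H^1} \lesssim \kappa^{-1} \| \tilde h(\xi,\cdot) \|_{L^2}$.
\end{proof}

\subsection{The cone} We use the coordinates $\zeta_1 = \tau + \xi_1$, $\zeta_2 = \xi_2$, $\zeta_3 = \tau - \xi_1$, in which the light cone is $\zeta_1 \zeta_3 = \zeta_2^2$. For a function $F$ on $\RR^3$, define a function $TF$ on $\RR^2$ by
$$ \widehat{TF}(\xi) = \hat F(\xi, |\xi|). $$
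The operator $T$ runs each time slice of $F$ back to time zero and adds up the results.

\begin{prop} \label{cone} Let $\lambda$ be large and $\lambda^\eps \le K \le \lambda^{1/10}$. Let $F$ be a Schwartz function with $\hat F$ supported where
\begin{equation} \label{conesupp} \lambda \le \zeta_1 \le (1+K^{-2}) \lambda, \qquad |\zeta_2| \le \zeta_1, \qquad |\zeta_3 - \zeta_2^2/\zeta_1| \le K. \end{equation}
Suppose that $X>0$ and $X \ge \|F\|_{L^1} + \lambda^{10} \|F\|_{L^1(|t| \ge 3)}$.
$$ \textrm{If } \alpha \ge X, \quad \textrm{then } \ |\{ |TF| > \alpha \}| \lesssim_\eps K^{50} X/\alpha. $$
\end{prop}

\begin{proof} In this proof, $\lessapprox$ hides a factor $C_\eps (\log \lambda)^{C_\eps}$. Following Pramanik and Seeger \cite{PS}, we cut $F$ into sectors in several steps, approximating the cone at each step by a cylinder over a parabola. Let $b = \zeta_2/\zeta_1$, and define the space-time vectors
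$$ p = (1,0,1), \qquad q(a) = (-a,1,-a), \qquad n(a) = (a^2-1, -2a, a^2+1). $$
Then $n' = -2q$ and $n'' = 2p$. On the set (\ref{conesupp}),
\begin{equation} \label{frame} p \cdot (\xi,\tau) = \zeta_1, \qquad q(a) \cdot (\xi,\tau) = \zeta_1 (b-a), \qquad n(a) \cdot (\xi,\tau) = \zeta_1 (b-a)^2 + \mathcal{E}, \end{equation}
where $|\mathcal{E}| \le K$.

\vskip5pt

{\bf The sectors.} Each sector $\theta$ has a width $s$, a center $a \in s\ZZ$, and a function $F_\theta$ with Fourier support in $\{|b-a| \le 2s\}$. We begin with $F$ itself, with $s=1$ and $a=0$. As long as $\lambda s^2 \ge K^3$, we split $F_\theta$ using the multipliers $\psi(K \eta_1 - j)$, $|j| \le 3K$, where $\eta_1 = q(a) \cdot (\xi,\tau)/(\lambda s)$. Since $|\eta_1 - (b-a)/s| \le 2K^{-2}$, the $j$-th piece belongs to a sector with width $s/K$ and center $a + js/K$. We discard pieces which vanish, so all centers are $O(1)$. The process stops after at most $1/\eps$ steps, and at each step $O_\eps(1)$ sectors share any given center.

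The final sectors have $K \le \lambda s^2 < K^3$. By (\ref{frame}), a final $F_\theta$ is adapted to the basis
$$ B_\theta = \Big( \frac{p}{\lambda},\ \frac{q(a)}{\lambda s},\ v_\theta \Big), \qquad v_\theta = \frac{n(a)}{\lambda s^2 (1+a^2)}. $$
Each splitting is a convolution with a rapidly decaying kernel on a line, at scale $K/(\lambda s) \le \lambda^{-1/2}$. Therefore
\begin{equation} \label{tails} \|F_\theta\|_{L^1} \lesssim_\eps X, \qquad \|F_\theta\|_{L^1(|t| \ge 4)} \lesssim_\eps \lambda^{-10} X. \end{equation}

\vskip5pt

{\bf The weight.} Let $\cM h = \max_v \cA_v |h|$. Here $v$ runs over the vectors of the bases $B_\theta$ and, for each sector that was split, over the vectors
\begin{equation} \label{vectors} \frac{K q(a)}{\lambda s}, \qquad \frac{K^2}{m \lambda s^2} \Big( n(a) + \frac{js}{K} n'(a) \Big), \qquad |j| \le 3K, \quad m = 1,2,4,\dots,K. \end{equation}
Fix $s$. The vectors $q(a)$ lie on a line, and the vectors $v_\theta$ lie on a circle. For the remaining vectors, fix $m$ and the residue of $a/s$ modulo 6. The tangent segments $\{ n(a) + h n'(a) : |h| \le 3s\}$ then join to form a convex polygonal curve circumscribed about the parabola $n(\cdot)$. So by Lemma \ref{maximal}, $\cM$ has norm at most $L/2$ on $L^2(\RR^3)$ for some $2 \le L \lessapprox 1$. We now use Rubio de Francia's iteration \cite{RdF}:
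$$ V = X^{1/2} + \sum_{k \ge 0} L^{-k} \cM^k (|F|^{1/2}). $$
This is a weight, and
$$ V^2 \ge |F|, \qquad \cM V \le L V, \qquad \| V - X^{1/2} \|_{L^2}^2 \le 4X. $$

Take a sector that was split, and restrict $F_\theta$ and $V$ to a plane
$$ y \mapsto z + y_1 \frac{q(a)}{\lambda s} + y_2 \frac{n(a)}{\lambda s^2}. $$
By (\ref{frame}) and $\lambda s^2 \ge K^3$, the restriction of $F_\theta$ has the Fourier support required in Proposition \ref{parabola}, and the functions $u_j$ there are the restrictions of the pieces of $F_\theta$. The vectors in that proposition become the vectors (\ref{vectors}), so $V$ obeys its hypothesis. We apply the proposition and integrate over the parallel planes. The weight is the same for every sector, so we can sum over sectors and iterate. We obtain
\begin{equation} \label{weighted} \sum_{\theta \textrm{ final}} \int |F_\theta|^2 V^{-2} \lessapprox \int |F|^2 V^{-2} \le X. \end{equation}

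\vskip5pt

{\bf Going back to time zero.} From now on, $\theta$ is a final sector. Let
$$ G = \{ x \in \RR^2 : \cA_{v_\theta} V(x,0) \le 2 \alpha^{1/2} \textrm{ for all } \theta \}. $$
Apply the second part of Lemma \ref{maximal} to $V - X^{1/2}$, with $\kappa = (\lambda s^2)^{-1} \ge K^{-3}$. Since $\alpha \ge X$, we get $|\RR^2 \setminus G| \lessapprox K^6 X/\alpha$.

For $z \in \RR^3$, let $y(z)$ be its coordinates in the basis $B_\theta$. Let $Z_\theta$ be the set of points $z$ with $|t| \le 4$ such that $|y(z - (x,0))| < K^4$ for some $x \in G$. We have $\cA_{B_\theta} V \le L^2 \cA_{v_\theta} V$, and so (\ref{slow}) gives $\cA_{B_\theta} V \lessapprox K^{24} \alpha^{1/2}$ on $Z_\theta$. By Lemma \ref{locconst} and (\ref{weighted}),
\begin{equation} \label{pruned} \sum_\theta \int_{Z_\theta} |F_\theta|^2 \lessapprox K^{48} \alpha X. \end{equation}

Parametrize the cone $\tau = |\xi|$ by $\rho = \zeta_1/\lambda$ and $\beta = (b-a)/s$. Let $\gamma_\theta(\xi)$ be a smooth bump in $(\rho,\beta)$, equal to 1 on $[1,2] \times [-2,2]$ and supported in $[1/2,3] \times [-3,3]$. Let $T_\theta$ be $T$ followed by the multiplier $\gamma_\theta$. Then
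$$ TF_\theta(x) = T_\theta F_\theta(x) = \int k_\theta((x,0) - z) F_\theta(z)\, dz, \qquad k_\theta(z) = \int \gamma_\theta(\xi) e(z \cdot (\xi,|\xi|))\, d\xi. $$
The phase is $\rho (y_1 + y_2 \beta + y_3 \beta^2/(1+a^2))$, where $y = y(z)$. If $|t| \le 4$, then $|y_3| \lesssim K^3 + s(|y_1| + |y_2|)$. If in addition $|y| \ge K^4$, then the gradient of the phase in $(\rho,\beta)$ is $\gtrsim |y|$, and integration by parts gives $|k_\theta(z)| \lesssim_\eps \lambda^{-10}$. We always have $|k_\theta| \lesssim \lambda^2$, and there are $\lesssim_\eps \lambda$ sectors. So by (\ref{tails}), for $x \in G$,
$$ TF(x) = \sum_\theta T_\theta(F_\theta 1_{Z_\theta})(x) + O_\eps(\lambda^{-1} X). $$
The error is at most $\alpha/2$. By Plancherel, $T$ is bounded from $L^2(|t| \le 4)$ to $L^2(\RR^2)$. The supports of the $\gamma_\theta$ have bounded overlap, so (\ref{pruned}) shows that the sum has squared $L^2$ norm $\lessapprox K^{48} \alpha X$. Chebyshev's inequality finishes the proof.
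\end{proof}

Remark. Weighted $L^2$ estimates involving Kakeya-type maximal functions are classical for Bochner--Riesz operators (cf. \cite{Ca}). There they give upper bounds in $L^p$ for $p>2$. Here the weight appears with a negative power, which gives a lower bound in $L^1$.

\section{Proof of Theorem \ref{discs} and Theorem \ref{caps}}

Both theorems follow from a local statement in the plane.

\begin{theorem} \label{local} Let $\rho \in C_c^\infty(\RR^2)$ be positive on the closed unit disc. Let $\mu$ be the counting measure of at most $N$ points in $\RR^2$, let $\nu = \mu - N \rho\, dx$, and let $D(x,r) = \nu(B(x,r))$. Then for large $N$,
$$ I := \int_0^2 \int_{|x| \le 5} |D(x,r)|\, r\, dx\, dr \gtrsim_{\rho,\eps} N^{1/4-\eps}. $$
\end{theorem}

Only the restriction of $\nu$ to $B(0,7)$ enters here. To get Theorem \ref{discs}, dilate the torus by 20 and take $\rho = 1/400$ on $B(0,7)$. To get Theorem \ref{caps}, use stereographic projection. It takes $\sigma$ to a measure with a smooth positive density, and every disc is the image of a cap. On the range $|x| \le 5$, $r \le 2$, the measure $d\sigma\, dh$ on caps is comparable to $r\, dx\, dr$.

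\begin{proof} We may assume that $I \le N^{1/4}$ and $\eps \le 1/200$. Let $K \sim N^\eps$ be a power of 2. We will show that $I \gtrsim K^{-60} N^{1/4}$.

\subsection{Choosing a frequency} Let $\phi$ be a radial Schwartz function with $\hat\phi = 1$ on $B(0,1)$ and $\hat\phi$ supported in $B(0,2)$. Write $\phi^R(x) = R^2 \phi(Rx)$, and put $R_1 = C N^{1/2}$. We have
$$ \int |\mu * \phi^{R_1}|^{1/2} \le N \int |\phi^{R_1}|^{1/2} \lesssim C^{-1} N^{1/2}, $$
while $\rho * \phi^{R_1} \to \rho$ uniformly. So if $C$ is large, then $|\nu * \phi^{R_1}| \gtrsim N$ on half of the unit disc.

The low frequencies are not responsible for this. Indeed, with $R_0 = N^{1/10}$,
$$ \nu * \phi^{R_0}(x) = - \int_0^\infty R_0^3\, \phi'(R_0 r) D(x,r)\, dr, $$
where $\phi'$ is the radial derivative. It decays rapidly and obeys $|\phi'(r)| \lesssim r$. So the $L^1$ norm of $\nu * \phi^{R_0}$ on the unit disc is $\lesssim R_0^4 I + 1 \lesssim N^{2/3}$.

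We cut the Fourier transform of $\phi^{R_1} - \phi^{R_0}$ into $O(K^2 \log N)$ smooth pieces $\gamma$ of the following kind. For some $N^{1/10} \lesssim \lambda \lesssim N^{1/2}$, and after a rotation, $\gamma$ is supported where $|\xi_2| \le \xi_1$ and where $|\xi| + \xi_1$ lies in the middle third of $[\lambda, (1+K^{-2})\lambda]$. Each derivative of $\gamma$ costs a factor $O(K^2/\lambda)$. By pigeonholing, for one of these pieces the function $f = \nu * \check\gamma$ satisfies
\begin{equation} \label{flarge} | \{ x \in B(0,1) : |f(x)| \ge 2 K^{-3} N \} | \ge K^{-3}. \end{equation}

\subsection{Making a wave} The standard asymptotics of the Bessel function $J_1$ say that, for $r |\xi| \ge 1$,
$$ \widehat{1_{B(0,r)}}(\xi) = \sum_\pm e(\pm r |\xi|)\, r^2 a_\pm(r|\xi|), $$
where $|a_\pm^{(k)}(s)| \lesssim_k s^{-3/2-k}$ and $s^{3/2} a_\pm(s)$ has a nonzero limit as $s \to \infty$. Fix a nonzero bump $\chi \ge 0$ supported in $(1,2)$, and let
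$$ J(\xi,\tau) = \int \chi(r) \widehat{1_{B(0,r)}}(\xi) e(-r\tau)\, dr. $$
The function $J$ and its $\tau$-derivatives decay rapidly in $\big| |\tau| - |\xi| \big|$. For large $|\xi|$, the function $J(\xi,|\xi|)$ is a symbol of order $-3/2$ with absolute value $\sim |\xi|^{-3/2}$. Define $g$ by $\hat g(\xi) = \gamma(\xi)/J(\xi,|\xi|)$. Then $\|g\|_{L^1} \lesssim K^4 \lambda^{3/2}$. Let $\chi_1$ be a bump equal to 1 on $B(0,4)$ and supported in $B(0,5)$, and put
$$ F_0(\cdot, r) = \chi(r)\, g * \big(\chi_1 D(\cdot,r)\big). $$
Then $F_0$ is supported in $1 \le r \le 2$, and $\|F_0\|_{L^1} \lesssim K^4 \lambda^{3/2} I$.

If $\chi_1$ were replaced by 1, we would have $TF_0 = f$ exactly. For $r \le 2$ and $|x| \ge 3$, the inverse Fourier transform of $\hat g(\xi) e(-r|\xi|)$ is $O((\lambda |x|)^{-100})$, by integration by parts. Since $|D| \lesssim N \lesssim \lambda^{10}$, it follows that
\begin{equation} \label{recover} TF_0 = f + O(1) \quad \textrm{on } B(0,1). \end{equation}

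It remains to arrange the Fourier support. Multiply $\hat F_0$ by a bump in $\tau/\lambda$ which equals 1 on $[1/4,2]$ and is supported in $[1/8,3]$, and call the result $\hat F_1$. Then
$$ \|F_1\|_{L^1} + \lambda^{10} \|F_1\|_{L^1(|r| \ge 3)} \lesssim \|F_0\|_{L^1}. $$
Next multiply $\hat F_1$ by a bump in $(\tau - |\xi|)/K$ which equals 1 near 0 and is supported in $[-1/10,1/10]$, and call the result $\hat F$. The function $F$ is Schwartz, $\hat F$ is supported in the set (\ref{conesupp}), and $TF = TF_0$.

The Fourier transform of $\chi(r) \chi_1(x) D(x,r)$ is the convolution in $\xi$ of $\hat\chi_1$ with $\hat\nu(\xi) J(\xi,\tau)$, and $|\hat\nu| \lesssim N$. So this transform and each of its derivatives are $O_k(N K^{-k})$, for every $k$, at distance $\gtrsim K$ from the double cone. The support of $\hat F_1 - \hat F$ lies at such a distance, inside a ball of radius $O(\lambda)$. Hence $\|F_1 - F\|_{L^1} \lesssim \lambda^{-10}$.

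We can now apply Proposition \ref{cone} with $X \sim K^4 \lambda^{3/2} I + 1$ and $\alpha = K^{-3} N$. By (\ref{flarge}) and (\ref{recover}), either $X > \alpha$ or $K^{-3} \lesssim K^{50} X/\alpha$. In both cases $X \gtrsim K^{-56} N$. Since $\lambda \lesssim N^{1/2}$, we get $I \gtrsim K^{-60} N^{1/4}$.
\end{proof}

\section{An example from Besicovitch sets}

In this section we prove Theorem \ref{example}. A small patch of a square grid affects a disc mainly when the circle crosses the patch with its normal in a short lattice direction. So the patch sends its discrepancy along a few families of light rays in $(x,r)$-space. We rotate the patches so that these rays crowd into a set of small measure. Besicovitch sets obstruct endpoint local smoothing estimates in a similar way (cf. \cite{W}).

For $\vartheta \in L^1(\TT^2;\RR)$ and an angle $\alpha$, define a map from $\TT^2 \times (0,1/2)$ to itself by
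$$ \Phi_{\vartheta,\alpha}(y,r) = (y + r e_{\vartheta(y) + \alpha}, r). $$
Let $\mathcal{G}(\alpha,\eta)$ be the set of $\vartheta$ for which there is an open set $O$ with
$$ |O| < \eta \quad \textrm{ and } \quad |\{ (y,r) : \Phi_{\vartheta,\alpha}(y,r) \notin O \}| < \eta. $$
To handle several angles at once, we use a density argument in the spirit of \cite{Ko}.

\begin{lemma} \label{dense} For every $\alpha$ and every $\eta>0$, the set $\mathcal{G}(\alpha,\eta)$ is open and dense in $L^1(\TT^2;\RR)$. \end{lemma}

\begin{proof} Suppose that $\vartheta_i \to \vartheta \in \mathcal{G}(\alpha,\eta)$. Along a subsequence the convergence holds almost everywhere. Since $O$ is open, Fatou's lemma shows that the same $O$ works for the late terms of the subsequence. So $\mathcal{G}(\alpha,\eta)$ is open.

For density, we use a theorem of Besicovitch (see \cite[Chapters 6 and 7]{Fa}): there is a compact set $E \subset \RR^2$ whose projection to the first axis is $[0,1]$ and whose projection in almost every direction has measure zero. Let $v(s)$ be the least $v$ with $(s,v) \in E$. For $j \in \ZZ$ and $s \in [j\delta, (j+1)\delta)$, put $v_\delta(s) = \delta v(s/\delta - j)$. Then $|v_\delta| \lesssim \delta$, and the points $(s + r v_\delta(s), r)$ all lie in one null subset of the plane.

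It is enough to approximate a function which is constant on each square of a grid. On a square where its value is $\vartheta_0$, let $s(y) = y \cdot e_{\vartheta_0 + \alpha + \pi/2}$ and put $\vartheta(y) = \vartheta_0 + \arcsin v_\delta(s(y))$. Then
$$ s(y + r e_{\vartheta(y) + \alpha}) = s(y) + r v_\delta(s(y)). $$
So the image of $\Phi_{\vartheta,\alpha}$ is a null set, and $\vartheta \in \mathcal{G}(\alpha,\eta)$. Now let $\delta \to 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}] Fix a large $M$ and a small $\eta$. By Lemma \ref{dense}, the intersection of the sets $\mathcal{G}(\arg k, \eta)$ over $k \in \ZZ^2$, $0 < |k| \le M$, is open and nonempty. So it contains a function $\vartheta$ which takes a constant value $\vartheta_j$ on each square $Q_j$ of some grid, where every $\tan \vartheta_j$ is a quadratic irrational. We keep $\vartheta$ fixed and let $N \to \infty$.

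Let $R_j$ be rotation by $\vartheta_j$. In each $Q_j$, place the points of an independent, uniformly random translate of $N^{-1/2} R_j \ZZ^2$. Call the resulting set $P$. As in \cite{Ke}, Parseval's identity gives, for any measurable $B \subset \TT^2$,
\begin{equation} \label{kendall} \EE \big| |P \cap B| - N|B| \big|^2 = N^2 \sum_j \sum_{k \ne 0} \big| \widehat{1_{B \cap Q_j}} (N^{1/2} R_j k) \big|^2, \end{equation}
where we view $Q_j$ as a subset of the plane. Take $B = B(x,r)$. By the divergence theorem, $\widehat{1_{B \cap Q_j}}(\xi)$ is a sum of integrals over $O(1)$ axis-parallel segments and $O(1)$ circular arcs.

A segment parallel to the $i$-th axis contributes $\lesssim |\xi|^{-1} \min(1, |\xi_i|^{-1})$. Quadratic irrationals are badly approximable. So for $|k| \sim H$, the numbers $(R_j k)_i$ are separated by $\gtrsim_\vartheta 1/H$ from each other and from 0. The total contribution of the segments to (\ref{kendall}) is therefore
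$$ \lesssim_\vartheta \sum_{H \ge 1 \textrm{ dyadic}} H^{-2} \sum_{l \ge 1} \min(N, H^2/l^2) \lesssim \sum_{H \ge 1 \textrm{ dyadic}} \min(1, N^{1/2}/H) \lesssim \log N. $$

An arc contributes $\lesssim |\xi|^{-3/2}$, by van der Corput's lemma. If the direction of $\xi$ is fixed and is not normal to the closed arc, then the contribution is $o(|\xi|^{-3/2})$. Let
$$ m_k(x,r) = \# \{ j : x - r e_{\vartheta_j + \arg k} \in \overline{Q_j} \}. $$
We conclude that $N^{-1/2}$ times (\ref{kendall}) is $O_\vartheta(1)$, uniformly in $(x,r)$. By dominated convergence in $k$, its upper limit as $N \to \infty$ is at most $C \sum_{k \ne 0} |k|^{-3} m_k(x,r)$, with an absolute constant $C$.

The function $m_k$ is the density of the image of Lebesgue measure under $\Phi_{\vartheta, \arg k}$. So $\int m_k = 1/2$. For $|k| \le M$, all but $\eta$ of this mass lies on a set of measure less than $\eta$, and Cauchy--Schwarz gives $\int m_k^{1/2} \le 2 \eta^{1/2}$. Taking square roots and integrating in $(x,r)$, we get
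$$ \limsup_{N \to \infty} N^{-1/4}\, \EE \int \big| |P \cap B(x,r)| - \pi r^2 N \big|\, dx\, dr \lesssim M^2 \eta^{1/2} + M^{-1/2}. $$

Finally, (\ref{kendall}) with $B = \TT^2$ involves only segments, so $\EE \big| |P| - N \big|^2 \lesssim_\vartheta \log N$. We can therefore add or delete points to make $|P| = N$ without changing the last estimate. Its right side is as small as we like if we choose first $M$ large and then $\eta$ small.
\end{proof}

\end{document}
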